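\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{SAC}{Strong Atiyah conjecture}

\newcommand\BZ{\mathbb{Z}}
\newcommand\BC{\mathbb{C}}
\newcommand\BF{\mathbf{F}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cV{\mathcal{V}}
\newcommand\Ex{\mathbb{E}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[The Strong Atiyah conjecture and amenable splittings]{The Strong Atiyah conjecture for sofic groups that split over amenable subgroups}
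\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that among sofic groups the Strong Atiyah conjecture is inherited by amalgamated products and HNN extensions over amenable subgroups. Nothing further is assumed about the structure of the vertex groups. In particular, the conjecture holds for graphs of principal congruence groups of odd prime level with virtually solvable edge groups.
\end{abstract}
\maketitle

\section{Introduction}

Atiyah asked in \cite{a76} which real numbers occur as $L^2$-Betti numbers of a cocompact $G$-space. Irrational values occur when $G$ has unbounded torsion \cite{a13}. For groups with bounded torsion there is a precise prediction, which we state for matrices. Let $\rk A$ be the von Neumann dimension of the closure of the image of a matrix $A$ over $\BC G$, acting on a sum of copies of $\ell^2(G)$.

\begin{SAC}
Suppose the least common multiple $\lcm G$ of the orders of the finite subgroups of $G$ is finite. Then $\lcm G\cdot \rk A\in\BZ$ for every matrix $A$ over $\BC G$.
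\end{SAC}

The conjecture has been proved for free groups and elementary amenable groups \cite{l93}, residually torsion-free elementary amenable groups \cite{s00}, torsion-free compact $p$-adic analytic groups \cite{fl06}, virtually cocompact special groups \cite{s14}, locally indicable groups \cite{jl20} and $3$-manifold groups \cite{kl24}. It also holds for certain finite index subgroups of mapping class groups \cite{fn26}. Where these results were first obtained with algebraic coefficients, the passage to $\BC$ is due to Jaikin-Zapirain \cite{j19}.

Much less is known about constructions that preserve the conjecture. The most basic test is an amalgamated product $G_1*_CG_2$ of two groups that satisfy it. S\'anchez-Peralta \cite{sp25} settled the case of finite $C$, and more generally that of graphs of groups with finite edge groups. For infinite $C$ one can often embed the group algebra in a division ring by amalgamating division rings \cite{fsp,fgs26}, but this does not by itself compute von Neumann dimensions. The results on such dimensions that we know of use the internal structure of the groups involved, such as maps onto $\BZ$ or a supply of torsion-free amenable quotients. They do not give an inheritance theorem even for $C=\BZ$.

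In this paper we prove one for all amenable edge groups. The only extra hypothesis is that the vertex groups are sofic, which holds for example if they are residually finite.

\begin{Definition}
Let $D$ be a positive integer. A group $G$ \emph{has denominator $D$} if $D\cdot\rk A\in\BZ$ for every matrix $A$ over $\BC G$.
\end{Definition}

\begin{Theorem}\label{main}
Let $G$ be the fundamental group of a graph of groups with sofic vertex groups and amenable edge groups. If every vertex group has denominator $D$, then so does $G$. In particular, if the vertex groups satisfy the Strong Atiyah conjecture, then $G$ satisfies the Strong Atiyah conjecture.
\end{Theorem}

The group $G$ is again sofic, so the theorem can be iterated. The vertex groups may have property (T), and then they have neither splittings nor infinite amenable quotients on which to base an induction. Linear groups are a source of such examples.

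\begin{Theorem}\label{linear}
Let $G$ be the fundamental group of a graph of groups with virtually solvable edge groups.
\begin{enumerate}[(i)]
\item Suppose each vertex group is virtually cocompact special or embeds in a torsion-free compact $p$-adic analytic group, where $p$ may depend on the vertex. Then $G$ satisfies the Strong Atiyah conjecture.
\item Suppose the graph is finite and the vertex groups are finitely generated subgroups of $\GL_n(\BC)$. Then the $L^2$-Betti numbers of all proper cocompact $G$-CW complexes are rational, with a common denominator.
\end{enumerate}
\end{Theorem}

To prove Theorem \ref{main}, we resolve the cokernel of a matrix by modules induced from the vertex and edge groups. The difficulty is to show that the resolution is exact on the left. Exactness could fail because of a linear relation whose coefficients lie in the von Neumann algebra of an edge group, and which cannot be seen over its group algebra. For the edge group $\BZ$, this would be a relation that holds only on an arc of the dual circle. Using a sofic approximation, we show that any such failure can be detected by random relations of bounded support. We then use amenability to replace the random relations with deterministic ones.

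Our argument needs both soficity and amenability. It does not settle the case of arbitrary edge groups, or the question studied in \cite{ls07,s14} of whether the conjecture passes to all finite extensions.

Section \ref{s:rank} contains the algebraic preliminaries, and Section \ref{s:amen} treats random relations over amenable groups. Theorem \ref{main} is proved in Sections \ref{s:main} and \ref{s:sofic}. In Section \ref{s:linear} we deduce Theorem \ref{linear}, and in Section \ref{s:example} we describe an amalgam to which the known approximation arguments do not apply.

\section{Ranks and definable submodules}\label{s:rank}

In this section we fix notation and attach a semisimple ring to every group with a denominator. Background can be found in \cite[Chapters 6 and 8]{l02}.

If $a$ is a matrix over a von Neumann algebra with a faithful normal tracial state, $\rk a$ denotes the unnormalized trace of its range projection. We have
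$$\rk(a+b)\le\rk a+\rk b,\qquad \rk(ab)\le\min(\rk a,\rk b),\qquad \rk a^*=\rk a .$$
Ranks are unchanged by trace-preserving inclusions. In particular, having denominator $D$ passes to subgroups.

Let $\cN(G)$ be the group von Neumann algebra and $\cU(G)$ its ring of affiliated operators, to which $\rk$ extends. We regard $\cU(G)^d$ as a left module of row vectors. The ring $\cU(G)$ is von Neumann regular. Every finitely generated submodule $L\le\cU(G)^d$ is the row space of a unique projection in $M_d(\cN(G))$, and
$$\cU(G)^d=L\oplus L^\perp,\qquad\text{where } L^\perp=\{c: Lc^*=0\}.$$
The trace of this projection is $\dim L$, and it vanishes only if $L=0$.

\begin{Definition}
A submodule $L\le \cU(G)^d$ is \emph{definable} if there are matrices $P,Q$ over $\BC G$ such that
$$L=\{a: aP+bQ=0\text{ for some row vector } b \text{ over } \cU(G)\}.$$
Let $\cR(G)$ be the set of all $r\in\cU(G)$ whose graph $\{(a,ar)\}\le \cU(G)^2$ is definable.
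\end{Definition}

Definable submodules are finitely generated. Suppose $H\le G$ and $(P,Q)$ defines $L$ over $H$. Then $(P,Q)$ defines $\cU(G)L$ over $G$, since every module over the regular ring $\cU(H)$ is flat. Hence $\cR(H)\subset\cR(G)$. Clearly $g\cR(H)g^{-1}=\cR(gHg^{-1})$ for $g\in G$.

\begin{Lemma}\label{dual}
Suppose $(P,Q)$ defines $L$. A column $c$ over $\cU(G)$ satisfies $Lc=0$ if and only if there is a column $y$ with $Py=c$ and $Qy=0$.
\end{Lemma}

\begin{proof}
The condition $Lc=0$ says that the functional $(a,b)\mapsto ac$ vanishes on the kernel of $(a,b)\mapsto aP+bQ$. It then factors through the image of this map. The image is a direct summand, so the functional extends and is given by a column $y$. The converse is immediate.
\end{proof}

The next lemma is a version of a standard fact about regular closures; compare \cite{ls12,j19}.

\begin{Lemma}\label{semisimple}
$\cR(G)$ is a subring of $\cU(G)$ containing $\BC G$, and the row space over $\cU(G)$ of any matrix over $\cR(G)$ is definable. If $G$ has denominator $D$, then such matrices have rank in $\frac1D\BZ$, and $\cR(G)$ is semisimple Artinian.
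\end{Lemma}

\begin{proof}
Definable submodules are closed under direct sums, intersections, and images and preimages under matrices over $\BC G$. Graphs of sums, products and matrices of elements of $\cR(G)$ are obtained by these operations, and so are their kernels and row spaces. This proves the first sentence.

By Lemma \ref{dual}, if $L$ is definable then so is $L^\perp$. Therefore, for $r\in\cR(G)$ the submodule
$$\{(ar+c,\,a): a\in(\ker r)^\perp,\ c\in(\cU(G)r)^\perp\}$$
is definable. It is the graph of an element $r'$ with $rr'r=r$, so $\cR(G)$ is regular.

The submodule of $\cU(G)^d$ defined by $(P,Q)$ has dimension $d-\rk\binom{P}{Q}+\rk Q$. If $G$ has denominator $D$, this lies in $\frac1D\BZ$. In particular, $\cR(G)$ has no family of more than $D$ nonzero orthogonal idempotents, and a regular ring with this property is semisimple Artinian.
\end{proof}

\section{Random relations over amenable groups}\label{s:amen}

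Throughout this section $C$ is a countable amenable group with denominator $D$. We show that approximate relations with random coefficients and bounded support are no more plentiful than exact relations over $\BC C$.

\begin{Definition}
Let $C$ act on a standard probability space $\Omega$, preserving the measure. A matrix $b$ over the von Neumann algebra $L^\infty(\Omega)\rtimes C$ is \emph{local} if $b=\sum_{c\in S}b_cc$, where $S\subset C$ is finite and the $b_c$ are matrices over $L^\infty(\Omega)$. We then say that $b$ is \emph{supported on $S$}.
\end{Definition}

A $d\times p$ matrix $a$ over $L^\infty(\Omega)\rtimes C$ gives a field of operators $a^\omega\colon\ell^2(C)^p\to\ell^2(C)^d$ on column vectors. For a local matrix,
$$(a^\omega\xi)(g)=\sum_c a_c(g\omega)\,\xi(c^{-1}g).$$
The law of $a^\omega$ is invariant under right translation by $C$, and the trace is the expected trace of the block at the identity. For finite $F\subset C$, let $\BC[F]^p$ be the space of vectors supported on $F$. The following estimates are the usual link between von Neumann dimension and F\o lner sets; compare \cite{e06}.

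\begin{Lemma}\label{count}
Let $a$ be a $d\times p$ matrix over $L^\infty(\Omega)\rtimes C$, let $R^\omega$ be the closure of the range of $a^\omega$, and let $F\subset C$ be finite. Then
\begin{enumerate}[(i)]
\item $\Ex\dim(R^\omega\cap\BC[F]^d)\le|F|\rk a$.
\item $\Ex\dim a^\omega(\BC[F]^p)\ge|F|\rk a$.
\item If $a$ is supported on $S$, then $\Ex\dim a^\omega(\BC[F]^p)\le|SF|\rk a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Compress the projection onto $R^\omega$ to $\BC[F]^d$. The result is a positive operator with expected trace $|F|\rk a$, and it fixes $R^\omega\cap\BC[F]^d$. This gives (i). Applying (i) to the projection onto the kernel of $a$ gives (ii). Applying it to the set $SF$ gives (iii).
\end{proof}

The proof of the next lemma selects a canonical subspace by minimizing a submodular function. This device is familiar from Harder--Narasimhan filtrations. Its use here, to turn an almost invariant object into an invariant one, is in the spirit of Bergman and Lenstra \cite{bl89}.

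\begin{Lemma}\label{descent}
Let $e\in M_d(\cN(C))$, and let $n$ be the largest rank of a matrix $c$ over $\BC C$ with $ec=0$. Let $\alpha(\delta)$ be the supremum of $\rk b$, taken over all $\Omega$ and all local matrices $b$ with $d$ rows such that $\rk(eb)\le\delta$. Then $\lim_{\delta\to0}\alpha(\delta)=n$.
\end{Lemma}

\begin{proof}
Let $\alpha$ denote the limit, which exists by monotonicity. Clearly $\alpha\ge n$. Fix $0<\eps<1$. We will construct a matrix $c_\eps$ over $\BC C$ with
\begin{equation}\label{ceps}
\rk c_\eps\ge\alpha-3\eps,\qquad \rk(ec_\eps)\le(d+1)\eps .
\end{equation}

Choose $0<\delta\le\eps$ with $\alpha(2\delta)\le\alpha+\eps^2$. Choose a local $d\times p$ matrix $b$, supported on $S$, with $\rk(eb)\le\delta$ and $\rk b\ge\alpha-\eps^2$. Let $R^\omega$ be the closure of the range of $b^\omega$. For a finite dimensional subspace $w\le(\BC C)^d$ put
$$\varphi(w)=\Ex\dim\big((w+R^\omega)/R^\omega\big),\qquad \psi(w)=\varphi(w)-\eps\dim w .$$
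Both functions are invariant under right translation, and
\begin{equation}\label{submod}
\psi(w_1+w_2)+\psi(w_1\cap w_2)\le\psi(w_1)+\psi(w_2).
\end{equation}

By Fatou's lemma, $\psi$ is lower semicontinuous on each Grassmannian of $\BC[F]^d$, so it attains a minimum on the subspaces of $\BC[F]^d$. By \eqref{submod} a sum of minimizers is a minimizer, so there is a largest one, $w(F)$. If $F_1\subset F_2$, then $\psi(w(F_1))\le\psi(w(F_1)\cap w(F_2))$, and \eqref{submod} gives $\psi(w(F_1)+w(F_2))\le\psi(w(F_2))$. Hence $w(F_1)\le w(F_2)$. Since also $w(Fh)=w(F)h$ for $h\in C$, the union
$$N=\bigcup_F w(F)$$
is a right $\BC C$-submodule of $(\BC C)^d$. Ranks over $\BC C$ are discrete, so there is a matrix $c_\eps$ with columns in $N$ whose range is dense in $\overline N\le\ell^2(C)^d$.

We first bound $\rk c_\eps$ from below. Put $w^\omega=b^\omega(\BC[F]^p)$, a subspace of $R^\omega\cap\BC[SF]^d$. Two independent copies of $b$, placed side by side, form a local matrix over $\Omega\times\Omega$. Its product with $e$ has rank at most $2\delta$, so its own rank is at most $\alpha+\eps^2$. Lemma \ref{count} now gives
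$$\Ex_{\omega'}\,\varphi(w^{\omega'})\le\Ex\dim(w^{\omega'}+w^\omega)-\Ex\dim w^\omega\le|SF|(\alpha+\eps^2)-|F|(\alpha-\eps^2).$$
It follows that
$$-\eps\dim w(SF)\le\psi(w(SF))\le\Ex_{\omega'}\,\psi(w^{\omega'})\le|SF|(\alpha+\eps^2)-(1+\eps)|F|(\alpha-\eps^2).$$
By Lemma \ref{count}(i), $\dim w(SF)\le|SF|\rk c_\eps$. Letting $F$ run through a F\o lner sequence, we get $\rk c_\eps\ge\alpha-\eps^2-2\eps\ge\alpha-3\eps$.

Next we bound $\rk(ec_\eps)$. Say $c_\eps$ has $m$ columns, all contained in $w(F_1)$. Then $c_\eps(\BC[F]^m)\le w(F_1F)$. Since $\psi(w(F_1F))\le\psi(0)=0$, we have $\varphi(w(F_1F))\le\eps d|F_1F|$. If $\pi$ is the range projection of $b$, Lemma \ref{count}(ii) gives
$$|F|\rk\big((1-\pi)c_\eps\big)\le\varphi\big(c_\eps(\BC[F]^m)\big)\le\eps d|F_1F| .$$
Using a F\o lner sequence again, $\rk((1-\pi)c_\eps)\le\eps d$. As $\rk(e\pi)=\rk(eb)\le\eps$, this proves \eqref{ceps}.

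Finally, take $\eps$ and $\eps'$ small. The matrix $(c_\eps\ c_{\eps'})$ has rank at most $\alpha\big((d+1)(\eps+\eps')\big)$, which is less than $\alpha+\frac1{2D}$. Each of $c_\eps$ and $c_{\eps'}$ has rank greater than $\alpha-\frac1{2D}$. All three ranks lie in $\frac1D\BZ$, so they are equal, and $c_\eps$ and $c_{\eps'}$ have the same range projection. Thus $\rk c_\eps$ and $\rk(ec_\eps)$ are independent of $\eps$ once $\eps$ is small. By \eqref{ceps}, $ec_\eps=0$ and $\rk c_\eps\ge\alpha$. Therefore $n\ge\alpha$.
\end{proof}

We need a version in which the relations hold between operators from a larger group.

\begin{Definition}
Let $G$ be a countable group containing $C$, and let $y$ be a matrix over $\cN(G)$. Define $n_C(y)$ to be the largest rank of a matrix $w$ over $\BC C$ with $wy=0$.
\end{Definition}

\begin{Theorem}\label{uncertainty}
Given $y$ and $\eps>0$, there is $\delta>0$ with the following property. Let $G$ act on a standard probability space $\Omega$, preserving the measure, and let $f$ be a local matrix over $L^\infty(\Omega)\rtimes C$. If $\rk(fy)\le\delta$ in $L^\infty(\Omega)\rtimes G$, then $\rk f\le n_C(y)+\eps$.
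\end{Theorem}

\begin{proof}
Let $E$ be the trace-preserving conditional expectation onto $L^\infty(\Omega)\rtimes C$, applied entrywise. The matrix $a=E(yy^*)$ has entries in $\cN(C)$ and does not depend on $\Omega$. Let $e$ be its support projection. For a matrix $w$ over $\BC C$ we have $waw^*=E(wyy^*w^*)$, so $wy=0$ if and only if $we=0$.

Suppose $\rk(fy)\le\delta$. There is a projection $p$ with $\tr p\le\delta$ and $fy(1-p)=0$. Put $a'=E(y(1-p)y^*)$, and let $e'$ be its support projection. Then $0\le a'\le a$ and $fa'f^*=0$, so $e'\le e$ and $fe'=0$. For $q=e-e'$ we have
$$\tr(qa)=\tr(q(a-a'))\le\tr(ypy^*)\le\|y\|^2\delta .$$
Hence, for every $s>0$,
$$\rk(ef^*)=\rk(fe)\le\tr q\le\tr 1_{(0,s)}(a)+\|y\|^2\delta/s .$$
With $s=\sqrt\delta$, the right side tends to $0$ with $\delta$, independently of $\Omega$ and $f$. Now apply Lemma \ref{descent} to $b=f^*$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

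Fix an $m\times n$ matrix $A_0$ over $\BC G$. We will write $n-\rk A_0$ as an Euler characteristic whose terms come from the vertex and edge groups. The one step that uses soficity is Lemma \ref{key}, whose proof is postponed to the next section.

We may replace $G$ by the subgroup generated by the support of $A_0$, since all hypotheses on the stabilizers pass to subgroups. Choose a vertex $o$ of the Bass--Serre tree, and a finite subtree $Y$ containing $o$ and all $go$ with $g$ in the support of $A_0$. Then $T=GY$ is a subtree with finite quotient. Orient its edges $G$-invariantly, and let $e^-$ and $e^+$ be the initial and terminal vertices of $e$. For a vertex or edge $c$, let $G_c$ be its stabilizer and put $\cR_c=\cR(G_c)$. By Lemma \ref{semisimple}, these rings are semisimple. Write $\cU=\cU(G)$.

Let $V=\cU^n/\cU^mA_0$. This is a projective module of dimension $n-\rk A_0$. Let $u_1,\dots,u_n\in V$ be the images of the standard basis. A row $r$ of $A_0$, with $j$th entry $\sum_g r_{g,j}\,g$, determines elements
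$$r_w=\sum_j\ \sum_{go=w}r_{g,j}\,gu_j\in V$$
indexed by the vertices $w$ of $Y$, and $\sum_wr_w=0$. For an edge $e$ of $Y$, let $r_e$ be the sum of the $r_w$ over the component of $Y-e$ containing $e^+$. The sum over the other component is $-r_e$, so
\begin{equation}\label{flux}
r_w=\sum_{e^+=w}r_e-\sum_{e^-=w}r_e .
\end{equation}

\begin{Definition}
For an edge $e$ of $T$, let $V_e\le V$ be the $\cR_e$-module generated by all $gr_{e'}$, where $r$ is a row of $A_0$, $e'$ is an edge of $Y$, and $ge'=e$. For a vertex $v$, let $V_v\le V$ be the $\cR_v$-module generated by the $V_e$ with $e$ incident to $v$, together with the $gu_j$ with $go=v$.
\end{Definition}

These modules are finitely generated, and $gV_c=V_{gc}$. Choose sets $\cE$ and $\cV$ of representatives for the orbits of edges and vertices, and put
$$C_1=\bigoplus_{e\in\cE}\cU\otimes_{\cR_e}V_e,\qquad C_0=\bigoplus_{v\in\cV}\cU\otimes_{\cR_v}V_v .$$
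By Lemma \ref{semisimple}, both have dimension in $\frac1D\BZ$. If $c=gc_0$ with $c_0\in\cE\cup\cV$ and $x\in V_c$, let $[x]_c=g\otimes g^{-1}x$. This is independent of $g$ and $\cR_c$-linear in $x$. Hence
$$\partial[x]_e=[x]_{e^+}-[x]_{e^-}$$
defines a $\cU$-linear map $\partial\colon C_1\to C_0$.

\begin{Lemma}\label{cokernel}
The map $[x]_v\mapsto x$ induces an isomorphism $\coker\partial\to V$.
\end{Lemma}

\begin{proof}
Consider the map $\cU^n\to\coker\partial$ that sends the $j$th basis vector to $[u_j]_o$. It sends a row $r$ of $A_0$ to $\sum_w[r_w]_w$, which by \eqref{flux} is $\sum_e\partial[r_e]_e$. So it induces a map $V\to\coker\partial$, and this is a right inverse of the given map. We must show that it is onto.

Its image contains every $[r_w]_w$. Summing \eqref{flux} over the component of $Y-e$ containing $e^+$ shows that the image also contains $[r_e]_{e^+}$, which equals $[r_e]_{e^-}$ in $\coker\partial$. These elements and the $[u_j]_o$ generate $\coker\partial$.
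\end{proof}

It remains to show that $\partial$ is injective. To do this we encode its kernel in a matrix over $\BC G$.

For $e\in\cE$ write $e^\pm=g_e^\pm v_e^\pm$, with $g_e^\pm\in G$ and $v_e^\pm\in\cV$. For each $c\in\cE\cup\cV$ choose a column $\xi_c$ of $d_c$ generators of $V_c$. By enlarging the columns $\xi_v$, we arrange that
$$\xi_e=g_e^\pm\,\iota_e^\pm\,\xi_{v_e^\pm}$$
for some matrices $\iota_e^\pm$ with entries $0$ and $1$. Let $L_c\le\cR_c^{d_c}$ be the module of rows $l$ with $l\xi_c=0$, so that $\cU\otimes_{\cR_c}V_c=\cU^{d_c}/\cU L_c$. By Lemma \ref{semisimple}, for $v\in\cV$ the submodule $\cU L_v$ is defined by a pair $(P_v,Q_v)$ of matrices over $\BC G_v$.

\begin{Definition}
Let $A$ be the following block matrix over $\BC G$, with block rows indexed by $\cE\cup\cV$ and block columns indexed by $\cV$. The block row $v$ consists of $Q_v$, placed in block column $v$. The block row $e$ is $A_e^+-A_e^-$, where $A_e^\pm$ consists of $g_e^\pm\iota_e^\pm P_{v_e^\pm}$, placed in block column $v_e^\pm$.
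\end{Definition}

Let $k_e\in\cU^{d_e}$ be given for each $e\in\cE$. The $v$-component of $\partial(\sum_ek_e\otimes\xi_e)$ is represented by the sum of the rows $\pm k_eg_e^\pm\iota_e^\pm$ with $v_e^\pm=v$. Therefore $\sum_ek_e\otimes\xi_e$ lies in $\ker\partial$ if and only if $(k_e)$ extends to a row vector in the left kernel of $A$.

Let $\Pi$ be the projection whose rows span the left kernel of $A$, and let $\Pi'$ be the projection whose columns span the right kernel. For $e\in\cE$, let $x_e$ be the block column of $\Pi$ indexed by $e$, and put $y_e=A_e^+\Pi'$.

\begin{Lemma}\label{key}
For every $e\in\cE$ we have $\rk x_e\le n_{G_e}(y_e)$.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $e\in\cE$. We first show that $n_{G_e}(y_e)\le\dim\cU L_e$.

Let $\eta\colon V\to\cU$ be $\cU$-linear. For $v\in\cV$, the column $\eta(\xi_v)$ is annihilated by $\cU L_v$. By Lemma \ref{dual} there is a column $z_v$ with $P_vz_v=\eta(\xi_v)$ and $Q_vz_v=0$. Let $z$ be the column with blocks $z_v$. For every $e'\in\cE$,
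$$A_{e'}^+z=\eta(\xi_{e'})=A_{e'}^-z .$$
Thus $Az=0$, that is, $z=\Pi'z$. If $w$ is a matrix over $\BC G_e$ with $wy_e=0$, then $\eta(w\xi_e)=wA_e^+z=0$. Since $V$ is projective and $\eta$ is arbitrary, $w\xi_e=0$. So the rows of $w$ lie in $L_e$, which proves the inequality.

The row space of $x_e$ consists of the components $k_e$ of all families that represent elements of $\ker\partial$. It contains $\cU L_e$, whose elements represent zero in $C_1$. By Lemma \ref{key}, its dimension is at most $\dim\cU L_e$, so it equals $\cU L_e$. This holds for every $e$, and therefore $\partial$ is injective. By Lemma \ref{cokernel},
$$n-\rk A_0=\dim V=\dim C_0-\dim C_1\in\tfrac1D\BZ .$$

For the last assertion of the theorem, take $D=\lcm G$, which is a multiple of $\lcm G_v$ for every vertex $v$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{s:sofic}

We keep the notation of the last section. Fix $e\in\cE$, and write $C=G_e$, $d=d_e$, $x=x_e$, $y=y_e$ and $B=A_e^+$. Our aim is to produce a local matrix to which Theorem \ref{uncertainty} applies.

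\begin{Definition}
Let $\BF\to G$ be a surjection from a finitely generated free group. A \emph{sofic approximation} of $G$ is a sequence of actions of $\BF$ on finite sets $X_k$ with the following property. The proportion of points fixed by $w\in\BF$ tends to $1$ if $w$ maps to the identity of $G$, and tends to $0$ otherwise.
\end{Definition}

We lift all our matrices to $\BC\BF$, and use a subscript $k$ for the complex matrices obtained from the permutation representation on $X_k$. We write $\rank$ for the ordinary rank. Three known results are needed.

\begin{Theorem}[{\cite{chr14}, see also \cite{es11}}]\label{issofic}
The fundamental group of a graph of groups with sofic vertex groups and amenable edge groups is sofic.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.3]{j19}}]\label{luck}
For every sofic approximation of $G$ and every matrix $M$ over $\BC G$, we have $\rank M_k/|X_k|\to\rk M$.
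\end{Theorem}

\begin{Theorem}[\cite{es11}]\label{tiles}
Let $(X_k)$ be a sofic approximation of $G$, and let $S\subset\BF$ be a finite set whose image generates an amenable subgroup. For each $\kappa>0$ there is $K$ such that, for large $k$, the set $X_k$ has a partition into \emph{tiles} with the following properties. Each tile has at most $K$ points and is connected by $S$-edges, and each $s\in S$ moves at most $\kappa|X_k|$ points out of their tiles.
\end{Theorem}

Fix a sofic approximation of $G$, which exists by Theorem \ref{issofic}. Regard a function $z\colon X_k\to\BC$ as a diagonal matrix. Let $A_k(z)$ be obtained from $A_k$ by replacing the summand $B_k$ of the block row $e$ with $zB_k$. Let $\mu_q$ be the group of $q$th roots of unity.

\begin{Lemma}\label{twist}
Given $q\ge1$ and $\delta>0$, there are $\kappa>0$ and a finite set $S\subset\BF$ mapping into $C$ such that the following holds for large $k$. Suppose $z\colon X_k\to\mu_q$, and for each $s\in S$ the functions $z$ and $z\circ s$ differ on at most $\kappa|X_k|$ points. Then
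$$\rank A_k(z)\le(\rk A+\delta)|X_k| .$$
\end{Lemma}

\begin{proof}
Suppose not. After passing to a subsequence, we obtain functions $z_k$ that violate the inequality, and such that $z_k$ and $z_k\circ s$ differ on $o(|X_k|)$ points for every $s\in\BF$ mapping into $C$.

Consider the group of sequences of monomial $X_k\times X_k$ matrices with nonzero entries in $\mu_q$. Divide it by the normal subgroup of sequences that differ from the identity in $o(|X_k|)$ columns. The quotient contains $G$ and the element $z=(z_k)$. This element commutes with $C$, and its $G$-conjugates commute with each other because they are diagonal.

Label each edge $ge$ of $T$ by $gzg^{-1}$, and label the edges in other orbits by $1$. For a vertex $v$, let $\lambda_v$ be the product of the labels along the geodesic from $o$ to $v$, with exponents $\pm1$ according to orientation. Then $g\lambda_vg^{-1}=\lambda_{go}^{-1}\lambda_{gv}$. It follows that $\theta(g)=\lambda_{go}\,g$ is a homomorphism, and that
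$$\theta(g)=\lambda_{gv}\,g\,\lambda_v^{-1}\qquad\text{for every vertex } v .$$
The matrix $Q_v$ is supported on $G_v$. For $e'\in\cE$, the matrix $A_{e'}^\pm$ is supported on elements that carry $v_{e'}^\pm$ to $e'^{\pm}$. Moreover $\lambda_{e'^+}=\lambda_{e'^-}$ for $e'\ne e$, while $\lambda_{e^+}=\lambda_{e^-}z$. Therefore $\theta(A)$ is obtained from $A(z)$ by multiplying block rows and block columns by invertible diagonal matrices. Explicitly, block row $e'$ is multiplied by $\lambda_{e'^-}$, block row $v$ by $\lambda_v$, and block column $v$ by $\lambda_v^{-1}$.

Represent $\theta$ by monomial representations $\theta_k$ of $\BF$ whose underlying permutations are the given ones. We have shown that
\begin{equation}\label{gauge}
\rank\theta_k(A)=\rank A_k(z_k)+o(|X_k|).
\end{equation}
The $\theta_k$ define actions on $X_k\times\mu_q$, and these form another sofic approximation of $G$. The permutation representation on $X_k\times\mu_q$ is a sum of $q$ monomial representations of degree $|X_k|$, one of which is $\theta_k$.

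For each of the $q$ summands, the normalized character converges to the regular character of $G$. By weak convergence of spectral measures, the normalized rank of $A$ in that summand has lower limit at least $\rk A$. By Theorem \ref{luck}, the average of these $q$ normalized ranks converges to $\rk A$. Hence each of them converges to $\rk A$. Together with \eqref{gauge}, this contradicts the choice of the $z_k$.
\end{proof}

The next lemma is linear algebra. Part (ii) rests on the observation that at a point of maximal rank, the derivative of a family of matrices pairs the left and right kernels to zero. This is standard in the study of spaces of matrices \cite{fr04}, and an analytic form of it underlies the proof of the Atiyah property in \cite{msy23}.

\begin{Lemma}\label{pencil}
Let $M(z)=M+\sum_{i=1}^l(z_i-1)M_i$ be a family of complex matrices, and let $r$ be its maximal rank for $z\in\BC^l$.
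\begin{enumerate}[(i)]
\item There is $z\in\mu_q^l$ with $\rank M(z)\ge r-\frac1q\sum_i\rank M_i$.
\item There are subspaces $W$ and $W'$ of the left and right kernels of $M$, each of codimension $r-\rank M$, such that $WM_iW'=0$ for all $i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Specialize the variables one at a time, working over the field of rational functions in those that remain. Suppose the generic rank just before $z_i$ is specialized is $r'$. A nonzero $r'\times r'$ minor has degree at most $\rank M_i$ in $z_i$. At $z_i=\zeta$ it vanishes to order at least the drop in rank. So for some $\zeta\in\mu_q$ the rank drops by at most $\frac1q\rank M_i$.

(ii) Suppose $\rank M(z)=r$, and let $uM(z)=0$ and $M(z)u'=0$. Since the rank is constant near $z$, the vector $u'$ extends to a holomorphic local section $u'(\cdot)$ of the right kernel. Differentiate the equation $M(\cdot)u'(\cdot)=0$ with respect to $z_i$ and multiply by $u$ on the left. This gives $uM_iu'=0$.

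Now let $z$ tend to $(1,\dots,1)$ through points of rank $r$. Along a subsequence, the two kernels converge in their Grassmannians. The limits are the required subspaces $W$ and $W'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $\delta>0$ and choose $q\ge d/\delta$. Take $S$ and $\kappa$ from Lemma \ref{twist}. For large $k$, take tiles $T_1,\dots,T_l\subset X_k$ from Theorem \ref{tiles}.

Restricting to functions $z$ that are constant on tiles makes $A_k(z)$ a family as in Lemma \ref{pencil}. Here $M=A_k$, and $M_i$ consists of $1_{T_i}B_k$ in the block row $e$, so $\sum_i\rank M_i\le d|X_k|$. By Lemma \ref{pencil}(i) and Lemma \ref{twist}, the maximal rank $r$ is at most $(\rk A+2\delta)|X_k|$. By Theorem \ref{luck}, for large $k$ we have
$$r-\rank A_k\le3\delta|X_k| .$$

Take $W$ and $W'$ from Lemma \ref{pencil}(ii). For $u\in W$, let $u_e$ be its block indexed by $e$. Let $f_k$ be the orthogonal projection whose row space is spanned by all $u_e1_{T_i}$, for $u\in W$ and $1\le i\le l$. Then $f_k$ is block diagonal with respect to the tiles, and
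$$u_e(1-f_k)=0\ \text{ for } u\in W,\qquad f_kB_kW'=0 .$$
Let $\Pi_k$ and $\Pi_k'$ be the projections onto the left and right kernels of $A_k$, and let $x_k$ be the block column of $\Pi_k$ indexed by $e$. Since $W$ and $W'$ have codimension at most $3\delta|X_k|$ in these kernels,
\begin{equation}\label{small}
\rank\big(x_k(1-f_k)\big)\le3\delta|X_k|,\qquad\rank(f_kB_k\Pi_k')\le3\delta|X_k| .
\end{equation}

Pass to the tracial ultraproduct of the algebras $M_{X_k}(\BC)$. It contains $\cN(G)$. The sequence $(\Pi_k)$ represents a projection that annihilates $A$, and by Theorem \ref{luck} this projection has the same trace as $\Pi$. So it equals $\Pi$. Similarly, $(\Pi_k')$ represents $\Pi'$.

Let $f$ be represented by $(f_k)$. Two points of a tile are joined by a word of length at most $K$ in $S^{\pm1}$. Hence $f=\sum_cf_c\,c$, where $c$ runs over a finite subset of $C$ and the entries of the $f_c$ lie in the ultraproduct of the diagonal algebras. These entries and their $G$-conjugates generate an algebra $L^\infty(\Omega)$, with a measure-preserving action of $G$ on a standard probability space $\Omega$. For $a\in L^\infty(\Omega)$ and $g\ne1$ we have $\tr(ag)=0$, because $g$ fixes $o(|X_k|)$ points. Therefore $L^\infty(\Omega)$ and $G$ generate $L^\infty(\Omega)\rtimes G$ with its usual trace, and $f$ is a local matrix over $L^\infty(\Omega)\rtimes C$.

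The rank of an element of the ultraproduct is at most the limit of the normalized ranks of its representatives. So \eqref{small} gives
$$\rk x\le\rk f+3\delta,\qquad\rk(fy)\le3\delta .$$
Given $\eps>0$, Theorem \ref{uncertainty} shows that $\rk f\le n_C(y)+\eps$ when $\delta$ is small enough. Letting $\delta$ and then $\eps$ tend to zero, we conclude that $\rk x\le n_C(y)$.
\end{proof}

\section{Graphs of linear groups}\label{s:linear}

To apply Theorem \ref{main} we need sofic vertex groups with known denominators. The following two results provide them. Both are stated over $\BC$, which is permitted by the base change theorem for sofic groups \cite{j19}.

\begin{Theorem}[\cite{fl06}]\label{FL}
Subgroups of torsion-free compact $p$-adic analytic groups have denominator $1$.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.2]{s14}}]\label{Sch}
Every virtually cocompact special group satisfies the Strong Atiyah conjecture.
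\end{Theorem}

\begin{proof}[Proof of Theorem \ref{linear}]
The edge groups are amenable. In both parts the vertex groups are residually finite, and hence sofic. Part (i) therefore follows from Theorems \ref{main}, \ref{FL} and \ref{Sch}.

For (ii), recall that a finitely generated subring of $\BC$ embeds in $\BZ_p$ for infinitely many primes $p$ \cite{c76}. So each vertex group embeds in $\GL_n(\BZ_p)$ for some odd $p$. The kernel of reduction modulo $p$ is a torsion-free compact $p$-adic analytic group of finite index. Restriction to a subgroup of index $i$ multiplies ranks by $i$, so Theorem \ref{FL} shows that each vertex group has a denominator. Let $D$ be a common multiple of these. By Theorem \ref{main}, $G$ has denominator $D$.

The chain modules of a proper cocompact $G$-CW complex, with complex coefficients, are finitely generated and projective over $\BC G$. Its $L^2$-Betti numbers are therefore integer combinations of ranks of matrices over $\BC G$, and so lie in $\frac1D\BZ$.
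\end{proof}

\begin{Remark}
A torsion-free hyperbolic group has a finite hierarchy over trivial and cyclic subgroups, which ends in hyperbolic groups that have no such splitting \cite{lt17}. Applying Theorem \ref{main} at each stage gives the following reduction.
\end{Remark}

\begin{Corollary}
If a torsion-free sofic hyperbolic group fails the Strong Atiyah conjecture, then so does one of its hyperbolic subgroups that does not split over a trivial or cyclic subgroup.
\end{Corollary}

\section{An amalgam of congruence subgroups}\label{s:example}

We close with an example. For an odd prime $\ell$, let $\Gamma(\ell)$ be the kernel of $\SL_3(\BZ)\to\SL_3(\BZ/\ell\BZ)$, and let $u_\ell=I+\ell E_{12}$. Consider
$$G=\Gamma(3)\ast_{u_3=u_5}\Gamma(5).$$
This group is torsion-free and finitely presented. Each factor satisfies the Strong Atiyah conjecture by Theorem \ref{FL}, but the two proofs use different primes and cannot be combined.

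To see this, recall that by the congruence subgroup property \cite{bms67}, the profinite completion of $\Gamma(\ell)$ is the product of a pro-$\ell$ group and the perfect groups $\SL_3(\BZ_p)$ for $p\ne\ell$. So $\Gamma(\ell)$ has no nontrivial map to a pro-$p$ group unless $p=\ell$. A torsion-free compact $p$-adic analytic group is pro-$p$. Whatever $p$ is, a map from $G$ to such a group therefore kills one of the factors, and in particular kills the edge group. Hence $G$ cannot be approximated by quotients covered by Theorem \ref{FL}.

Both factors have property (T). Their amenable quotients are finite, so $G$ has no nontrivial torsion-free amenable quotient, and the approximations used in \cite{s00,ls07,s14} are unavailable. Finite index subgroups of the factors have finite abelianization, so $G$ is not virtually locally indicable, and in particular is not virtually special. Finally, the edge group is infinite, so \cite{sp25} does not apply to this splitting.

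On the other hand, both factors are residually finite and the edge group is cyclic. By Theorem \ref{main}, every matrix over $\BC G$ has integer rank, and all $L^2$-Betti numbers of free cocompact $G$-CW complexes are integers.

\end{document}
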